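\documentclass[10pt]{amsart}

\usepackage{amsfonts,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ptl}{\partial}
\newcommand{\VV}{\mathbf{V}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\EE}{\mathrm{E}}
\newcommand{\escpr}[1]{\langle #1\rangle}
\DeclareMathOperator{\intt}{int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title{Sharp isoperimetric and waist inequalities in $\ell_p$-balls}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We find the least-area way of cutting the unit ball $B_p^n$ of $\ell_p^n$, $2<p<\infty$, into two parts of equal volume: the only solutions are the coordinate hyperplanes. This gives the exact Cheeger constant of $B_p^n$, and a Gaussian isoperimetric inequality with the best constant. We also compute the waist of $B_p^n$ in every codimension $k$: for any map to $\rr^k$ with rectifiable fibers, the supremum of the measures of the fibers is at least the volume of $B_p^{n-k}$. These results were known for the Euclidean ball and for the cube. For linear maps they reduce to a theorem of Meyer and Pajor.
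\end{abstract}

\maketitle

\section{Introduction}

This paper deals with two minimization problems in the convex bodies
\[
B_p^n=\Big\{x\in\rr^n:\sum_{i=1}^n|x_i|^p\le 1\Big\}.
\]
The \emph{bisection problem} asks for the hypersurfaces of least area that divide a convex body $C\subset\rr^n$ into two parts of equal volume. Its analogue in codimension $k$ is the \emph{waist problem}, which asks how small all the fibers of a map from $C$ to $\rr^k$ can be made. The answer is the \emph{waist}
\begin{equation}
\label{eq:waist}
\WW_k(C)=\inf_f\,\sup_{c\in\rr^k}H^{n-k}(f^{-1}(c)).
\end{equation}
Here $f$ runs over the continuous maps whose fibers of finite measure are rectifiable, a class which contains the real analytic and the piecewise linear maps.

Exact solutions are known for very few bodies. The Euclidean ball is best bisected by a hyperplane through its center, see Bokowski and Sperner \cite{bo-sp}. The cube is best bisected by a hyperplane parallel to a facet, by a theorem of Hadwiger \cite{had} which Barthe and Maurey \cite{ba-ma} reproved by transporting the Gaussian measure. For product spaces see Barthe \cite{barthe} and the recent work of Yu \cite{yu}. Gromov \cite{gromov} computed the waists of the sphere and of the Gaussian space. Klartag \cite{klartag} deduced from this the waist of the cube, confirming a conjecture of Guth, and Akopyan and Karasev \cite{ak} obtained that of the Euclidean ball, answering a question of Gromov. Boxes and ellipsoids are covered by the same works, and further examples can be found in \cite{ahk}.

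Between the ball and the cube lie the bodies $B_p^n$ with $2<p<\infty$. For them the \emph{linear} versions of both problems were solved in 1988 by Meyer and Pajor \cite{me-pa}. Extending Vaaler's theorem for the cube \cite{vaaler}, they proved that every $d$-dimensional central section of $B_p^n$ has volume at least $|B_p^d|$. For curved competitors, isoperimetric inequalities that are optimal up to a universal factor are due to Sodin \cite{sodin} for $p\le 2$, and to Lata{\l}a and Wojtaszczyk \cite{la-wo} for $p\ge 2$. Waist estimates for general convex bodies, with a loss exponential in the dimension of the fibers, appear in \cite{klartag}. Leaving aside fibers of dimension one, we know of no value $2<p<\infty$ for which either nonlinear problem had been solved.

We solve both problems for all $2<p<\infty$ and all dimensions. In Theorem~\ref{thm:isop} we prove that a set $E$ occupying a fraction $v$ of $B_p^n$ has relative perimeter at least
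\[
|B_p^{n-1}|\,\frac{I_\gamma(v)}{I_\gamma(1/2)},
\]
where $I_\gamma$ is the Gaussian isoperimetric profile. We also show that the coordinate half-balls are the only minimizers for $v=1/2$. The exact Cheeger constant follows, Corollary~\ref{cor:cheeger}. In Theorem~\ref{thm:waist} we prove the nonlinear Meyer--Pajor theorem
\[
\WW_k(B_p^n)=|B_p^{n-k}|,\qquad 1\le k\le n-1,
\]
which is extended to $\ell_p$-balls with unequal axes in Corollary~\ref{cor:axes}. Both theorems fail for $p<2$, Remark~\ref{rem:p<2}. For $k=1$ no regularity of the map is needed, Corollary~\ref{cor:level}. For $k\ge2$ we do use the rectifiability of the fibers, whereas \cite{klartag} and \cite{ak} treat all continuous maps in terms of the lower Minkowski content. We do not obtain that version here.

The results of \cite{ba-ma}, \cite{klartag} and \cite{ak} come from measure-preserving contractions defined on a Gaussian space or on a sphere. No contraction of a Gaussian space can give the sharp constant for $B_p^n$, see Remark~\ref{rem:contraction}. We use instead the radial projection of a product measure onto $B_p^n$ found by Barthe, Gu\'edon, Mendelson and Naor \cite{bgmn}, which was applied to isoperimetry in \cite{sodin}. We compose it with the coordinatewise transport of the Gaussian measure, as in \cite{barthe}. The resulting map is not a contraction. Our main estimate, Theorem~\ref{thm:jacobian}, says that its normalized Jacobians are nevertheless at most one \emph{on average over the radial variable}, at every point and in every direction. This is all that is needed to transfer the Gaussian inequalities without loss.

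Section~2 contains the notation and the results that we quote. In Section~3 we prove three inequalities for a transport map of the real line, and in Section~4 we deduce from them the estimate for the Jacobians. The isoperimetric problem is treated in Section~5, and the waist in Section~6.

\section{Preliminaries}

We fix an exponent $2<p<\infty$ and a dimension $n\ge2$. We write $H^d$ for the $d$-dimensional Hausdorff measure, $|E|$ for the volume of $E$, and $\omega_k$ for the volume of the Euclidean unit ball of $\rr^k$. The closed $r$-neighborhood of a set $A$ is $A_r$. If $C\subset\rr^n$ is a convex body and $E\subset C$ is measurable, then $P_C(E)$ is the perimeter of $E$ in $\intt(C)$. When it is finite, it equals $H^{n-1}(\ptl^*E\cap\intt(C))$, where $\ptl^*E$ is the reduced boundary.

As in \cite[3.2.14]{fed}, a set is \emph{$d$-rectifiable} if it is a Lipschitz image of a bounded subset of $\rr^d$. We call a continuous map $f:\intt(C)\to\rr^k$ \emph{admissible} if, whenever a fiber has finite $H^{n-k}$ measure, its compact subsets are $(n-k)$-rectifiable. The infimum in \eqref{eq:waist} is taken over these maps. Piecewise linear maps and $C^1$ submersions are admissible. So are real analytic maps, since a compact subanalytic set of dimension $d$ is the image of a compact $d$-dimensional manifold under an analytic map \cite[Thm.~0.1]{bi-mi}.

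Let $\gamma_m$ be the standard Gaussian measure on $\rr^m$. The Gaussian isoperimetric profile $I_\gamma:[0,1]\to\rr$ is given by $I_\gamma(\gamma_1(-\infty,t))=(2\pi)^{-1/2}e^{-t^2/2}$. It is continuous and concave, it vanishes at $0$ and $1$, and $I_\gamma(1/2)=(2\pi)^{-1/2}$. We shall use the following three results.

\begin{theorem}[Bobkov \cite{bobkov}]
\label{thm:bobkov}
If $\phi:\rr^m\to[0,1]$ is locally Lipschitz, then
\[
I_\gamma\Big(\int\phi\,d\gamma_m\Big)\le\int\sqrt{I_\gamma(\phi)^2+|\nabla\phi|^2}\,d\gamma_m.
\]
\end{theorem}

\begin{theorem}[Gromov \cite{gromov}, see {\cite[Thm.~1.1]{klartag}}]
\label{thm:gromov}
Let $1\le k\le m$. Every continuous map $\rr^m\to\rr^k$ has a fiber $A$ such that $\gamma_m(A_r)\ge\gamma_k(\{|t|\le r\})$ for all $r>0$.
\end{theorem}

\begin{theorem}[{\cite[3.2.39]{fed}}]
\label{thm:minkowski}
If $A\subset\rr^m$ is compact and $(m-k)$-rectifiable, then $|A_r|/(\omega_kr^k)\to H^{m-k}(A)$ as $r\to0$.
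\end{theorem}

We may cut such a set $A$ along a fine grid whose walls meet it in $H^{m-k}$-null sets, and apply Theorem~\ref{thm:minkowski} to each piece. This shows that, for every continuous $\varphi\ge0$,
\begin{equation}
\label{eq:weighted}
\limsup_{r\to0}\frac{1}{\omega_kr^k}\int_{A_r}\varphi\le\int_A\varphi\,dH^{m-k}.
\end{equation}

Finally we fix a convenient scale. Set
\begin{equation}
\label{eq:V}
\ell=\frac{\sqrt{\pi/2}}{\Gamma(1+1/p)},\qquad V(y)=\Big|\frac y\ell\Big|^p,\qquad \la=\frac12+\frac1p.
\end{equation}
Then $\int_\rr e^{-V}=\sqrt{2\pi}$ and $2/p<\la<1$. For $x\in\rr^n$ we put $\VV(x)=\sum_iV(x_i)$, and we work with the body $K=\ell B_p^n=\{\VV\le1\}$. From $|B_p^m|=(2\Gamma(1+1/p))^m/\Gamma(1+m/p)$ we get
\begin{equation}
\label{eq:kappa}
\kappa_m:=|\ell B_p^m|=\frac{(2\pi)^{m/2}}{\Gamma(1+m/p)}.
\end{equation}

\section{Transport of the Gaussian measure on the line}

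Let $\tau:\rr\to\rr$ be the odd increasing diffeomorphism defined by
\begin{equation}
\label{eq:tau}
\int_0^{\tau(y)}e^{-s^2/2}\,ds=\int_0^ye^{-V(s)}\,ds.
\end{equation}
Its inverse takes $\gamma_1$ to the probability measure with density $(2\pi)^{-1/2}e^{-V}$. The function $g=1/\tau'=e^{V-\tau^2/2}$ is even, $g(0)=1$, and
\begin{equation}
\label{eq:ode}
g'=gV'-\tau,\qquad g''=g'V'+gV''-\frac1g.
\end{equation}
The bound $g\le1$ is the known contraction property of this transport, see \cite{barthe}. We need more precise information.

\begin{lemma}
\label{lem:monotone}
The function $g$ is strictly decreasing on $[0,\infty)$. In particular $g\le 1$, and $y\le\tau(y)\le y/g(y)$ for $y\ge0$.
\end{lemma}

\begin{proof}
By \eqref{eq:ode} we have
\[
(e^{-V}g')'=e^{-V}\,\frac{g^2V''-1}{g}.
\]
As $g'(0)=V''(0)=0$, we get $g'(y)<0$ for small $y>0$. Suppose that $g'$ has a first positive zero $y_1$. At this point $g^2V''\ge1$ and $(g^2V'')'=g^2V'''>0$. So $g^2V''>1$ and $g'>0$ immediately to the right of $y_1$. While these two inequalities hold, both $g^2V''$ and $e^{-V}g'$ increase. They therefore hold on all of $(y_1,\infty)$, and $g'\ge c\,e^V$ for some $c>0$ and all large $y$. Then $\tau'=1/g$ is integrable and $\tau$ is bounded, which is false.

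The bounds for $\tau$ follow from $1\le\tau'\le1/g(y)$ on $[0,y]$.
\end{proof}

\begin{lemma}
\label{lem:tail}
For all $y\in\rr$ we have $p\,g(y)^2\,V(y)\le\la y^2$.
\end{lemma}

\begin{proof}
For $y>0$ let $F=pg^2V/y^2=g^2V'/y$. This is a constant multiple of $g^2y^{p-2}$, so $F(0^+)=0$. By \eqref{eq:tau} we have $\int_y^\infty e^{-V}=\int_\tau^\infty e^{-s^2/2}ds$. As $y\to\infty$ this gives $e^{-V}/V'\sim e^{-\tau^2/2}/\tau$. Hence $gV'\sim\tau$ and $\tau^2\sim2V$, and
\[
F=\frac{(gV')^2}{pV}\to\frac2p<\la.
\]
So it is enough to prove $F\le\la$ at a local maximum $y>0$ of $F$.

At such a point write $\eta=(p-2)g^2/(2y^2)$. The condition $(\log F)'=0$ reads $g'=-(p-2)g/(2y)$. By \eqref{eq:ode} and Lemma~\ref{lem:monotone},
\begin{equation}
\label{eq:first}
F+\eta=\frac gy\,(gV'-g')=\frac{g\tau}{y}\le1.
\end{equation}
The condition $(\log F)''\le0$ reads $gg''\le(g')^2+\eta=\frac p2\,\eta$. On the other hand, \eqref{eq:ode} and $V''=(p-1)V'/y$ give
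\[
gg''=-\frac{p-2}{2}\,F+(p-1)F-1=\frac p2\,F-1.
\]
Hence $F-\eta\le2/p$. Adding this to \eqref{eq:first} we obtain $F\le\la$.
\end{proof}

\begin{lemma}
\label{lem:center}
For all $y\in\rr$ we have $1-g(y)^2\ge\la y^2-2V(y)$.
\end{lemma}

\begin{proof}
Put $z=2V(y)$. Since $g\le1$, we may assume that $y>0$ and $z<\la y^2$.

We first bound $\ell$. The convex function $\log\Gamma$ lies above its tangent lines at $3/2$ and at $1$. Their slopes are $2-\gamma_0-2\log2$ and $-\gamma_0$, where $\gamma_0=0.577\ldots$ is Euler's constant. Inserting them in \eqref{eq:V} we get
\begin{align*}
p\log\ell&\le\log2+\tfrac12(2-\gamma_0-\log2)(p-2)\le\log2+0.37\,(p-2),\\
p\log\ell&\le\tfrac p2\log\tfrac\pi2+\gamma_0\le0.23\,p+0.58.
\end{align*}
The first bound does not exceed $\log(2(p-1))$ at $p=2$ and $p=4$, and the second does not exceed it at $p=4$ and $p=8$. Using the concavity of the logarithm for $p\le8$, and the second bound for $p\ge8$, we obtain
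\begin{equation}
\label{eq:ell}
\ell^p\le2(p-1)\quad\text{if }p\le8,\qquad\qquad\ell^2<2\quad\text{if }p\ge8.
\end{equation}

Assume that $p\le8$, and let $a=y^2-z>0$. By \eqref{eq:ell},
\[
\frac ay\le y-\frac{y^{p-1}}{p-1}\le\frac{p-2}{p-1}.
\]
As $p(p-2)\le(p-1)^2$, this gives $a^2/2\le\frac{p-2}{2p}\,y^2=(1-\la)y^2$. Since $\tau\ge y$ we have $g^2=e^{z-\tau^2}\le e^{-a}$. Therefore
\[
1-g^2\ge a-a^2/2\ge\la y^2-z.
\]

Assume now that $p\ge8$, so that $\la\le5/8<2/\pi$. If $y\ge\ell$, then $z\ge2y^2/\ell^2>y^2$ by \eqref{eq:ell}, which has been excluded. So $y<\ell$ and $z<2$. We now use Jensen's inequality, then \eqref{eq:tau}, and then the inclusion of $[0,\tau]^2$ in a quarter disc of radius $\sqrt2\,\tau$. They give
\[
y^2e^{-z/(p+1)}\le\Big(\int_0^ye^{-V}\Big)^2=\Big(\int_0^\tau e^{-s^2/2}ds\Big)^2\le\frac\pi2\,\big(1-e^{-\tau^2}\big).
\]
Multiplying by $\frac2\pi e^z$ we get $g^2\le e^z-\la y^2e^{2z/3}$. As $\la y^2>z$, it follows that
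\[
g^2+\la y^2-z\le e^z-z-\la y^2(e^{2z/3}-1)\le e^z-ze^{2z/3}.
\]
The last expression is at most $1$, because for $0\le z\le4$
\[
e^z-1=2e^{z/2}\sinh(z/2)\le z\,e^{z/2+z^2/24}\le z\,e^{2z/3}.\qedhere
\]
\end{proof}

\section{The radial projection and its mean Jacobians}

We write the points of $\rr^{n+2}$ as $(t,\zeta)\in\rr^n\times\rr^2$, and we put $y_i=\tau^{-1}(t_i)$. For $\eps>0$ we define
\begin{equation}
\label{eq:theta}
U=\VV(y)+\tfrac12|\zeta|^2+\eps,\qquad\Theta_\eps(t,\zeta)=U^{-1/p}\,y\in\intt(K).
\end{equation}
For $\eps=0$ this is the representation of the uniform measure on $K$ given in \cite{bgmn}, written in Gaussian coordinates. The parameter $\eps$ only serves to remove the singularity at the origin.

For $x\in K$ and $u>0$ we set
\[
g_i=g(u^{1/p}x_i),\qquad\xi_i=\frac{V'(x_i)}p,\qquad\sigma^2=\frac{2}{p^2}\,u^{2/p-1}\,(1-\VV(x)).
\]
Observe that $x_i\xi_i=V(x_i)$. We consider on $\rr^n$ the quadratic form
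\begin{equation}
\label{eq:Q}
Q_{x,u}(a)=\sum_{i=1}^ng_i^2\,\big(a_i-\escpr{a,x}\,\xi_i\big)^2+\sigma^2\escpr{a,x}^2.
\end{equation}

\begin{lemma}
\label{lem:theta}
The map $\Theta_\eps$ has the following properties.
\begin{enumerate}
\item[(i)] $(\Theta_\eps,\zeta)$ is a $C^1$ diffeomorphism from $\rr^{n+2}$ onto $\intt(K)\times\rr^2$.
\item[(ii)] The image of $\gamma_{n+2}$ under $(\Theta_\eps,U)$ has a density on $K\times(0,\infty)$ which is at most $e^\eps(2\pi)^{-n/2}u^{n/p}e^{-u}$.
\item[(iii)] At any point where $\Theta_\eps=x$ and $U=u$, and for all $a\in\rr^n$,
\[
|\nabla\escpr{a,\Theta_\eps}|^2\le u^{-2/p}\,Q_{x,u}(a).
\]
In particular, $\Theta_\eps$ is Lipschitz.
\end{enumerate}
\end{lemma}

\begin{proof}
The inverse map in (i) is given by
\[
U=\frac{\frac12|\zeta|^2+\eps}{1-\VV(x)},\qquad t_i=\tau(U^{1/p}x_i).
\]

Under $\gamma_{n+2}$, the variable $\frac12|\zeta|^2$ is exponential and independent of $y$. So $(y,U)$ has density $(2\pi)^{-n/2}e^{\eps-u}$ on the set $\{u>\VV(y)+\eps\}$. The substitution $y=u^{1/p}x$ proves (ii).

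We have $dy_i/dt_i=g(y_i)$ and $V'(y_i)=pu^{1-1/p}\xi_i$. Hence
\[
\ptl_{t_i}\escpr{a,\Theta_\eps}=u^{-1/p}g_i\big(a_i-\escpr{a,x}\,\xi_i\big),\qquad
\nabla_\zeta\escpr{a,\Theta_\eps}=-\frac{\escpr{a,x}}{pu}\,\zeta.
\]
As $|\zeta|^2\le2u(1-\VV(x))$, the inequality in (iii) follows. Its right side is bounded for $u\ge\eps$ and $|a|=1$, so $\Theta_\eps$ is Lipschitz.
\end{proof}

If $N\subset\rr^n$ is a linear subspace, $\det_NQ$ will denote the determinant of the restriction of $Q$ to $N$ in an orthonormal basis. We shall average with respect to the probability densities
\[
\rho_d(u)=\frac{u^{d/p}e^{-u}}{\Gamma(1+d/p)},\qquad u>0.
\]

\begin{theorem}
\label{thm:jacobian}
Let $1\le k\le n-1$ and $d=n-k$. For every $x\in K$ and every $k$-dimensional subspace $N\subset\rr^n$ we have
\begin{equation}
\label{eq:jacobian}
\int_0^\infty{\det}_NQ_{x,u}\;\rho_d(u)\,du\le1.
\end{equation}
If $k=1$, $N$ is spanned by $\nu$, and equality holds, then $x_i\nu_i=0$ for all $i$.
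\end{theorem}

\begin{proof}
We write $\rho=\rho_d$ and $V_i=V(x_i)$. We regard $g_i$ and $h_i=1-g_i^2$ as functions of $u$. By Lemma~\ref{lem:monotone} they are monotone and absolutely continuous, and $h_i(0)=0$. For $I\subset\{1,\dots,n\}$ we put $w_I=\prod_{i\in I}g_i^2$, and we denote by $e_I$ the corresponding element of the standard basis of the exterior algebra. Below, $I$ runs over the sets with $k$ elements and $J$ over those with $k-1$ elements.

\smallskip
\emph{Step 1. Reduction to vectors with $d+1$ coordinates.} Let $D$ be the diagonal matrix with entries $g_i$, and let $b=(D\xi,-\sigma)\in\rr^{n+1}$. Identifying $\rr^n$ with $\rr^n\times\{0\}$, we have $Q_{x,u}(a)=|Da-\escpr{a,x}b|^2$.

Let $\omega$ be a unit $k$-vector spanning $N$. For each $J$ define $\nu^J\in\rr^n$ and $s_J\in\rr$ by
\[
\nu_i^J=\escpr{\omega,e_i\wedge e_J},\qquad s_J=\escpr{\nu^J,x}.
\]
The vector $\nu^J$ is supported on the $d+1$ indices outside $J$. The contraction of $\omega$ with $x$ is $\theta=\sum_Js_Je_J$. Since $b\wedge b=0$, the map $a\mapsto Da-\escpr{a,x}b$ takes $\omega$ to $D\omega-b\wedge D\theta$. The squared norm of this $k$-vector is $\det_NQ_{x,u}$. Expanding it and using $|b\wedge D\theta|\le|b|\,|D\theta|$, we find
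\begin{equation}
\label{eq:expand}
1-{\det}_NQ_{x,u}\ge\sum_I\escpr{\omega,e_I}^2(1-w_I)+\sum_Jw_J\Big(2s_J\sum_ig_i^2\xi_i\nu^J_i-|b|^2s_J^2\Big).
\end{equation}
The product rule gives $1-w_I(u)=\sum_{i\in I}\int_0^uw_{I\setminus\{i\}}\,h_i'$. So the first sum in \eqref{eq:expand} equals
\[
\sum_J\sum_{i\notin J}(\nu^J_i)^2\int_0^uw_J\,h_i'.
\]

We now fix $J$ and drop it from the notation. Let $q=\int_0^\infty w\rho>0$, and write $\EE[\psi]=q^{-1}\int_0^\infty\psi w\rho$. Define
\[
A_i=\EE[g_i^2],\qquad M=\EE[|b|^2],\qquad\Lambda_i=\frac1q\int_0^\infty\Big(\int_0^uwh_i'\Big)\rho(u)\,du.
\]
When \eqref{eq:expand} is integrated against $\rho$, the contribution of $J$ to the right side is $qS$, where
\begin{equation}
\label{eq:S}
S=\sum_i\Lambda_i\nu_i^2+2s\sum_iA_i\xi_i\nu_i-Ms^2.
\end{equation}
So it suffices to prove that $S\ge0$.

\smallskip
\emph{Step 2. Bounds for the coefficients.} Let $\beta=\frac\la p\,\EE[u^{2/p-1}]$. Lemma~\ref{lem:tail} at $y=u^{1/p}x_i$ gives $g_i^2V_i\le\frac\la p\,u^{2/p-1}x_i^2$. Taking averages, and recalling that $x_i\xi_i=V_i$, we get
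\begin{equation}
\label{eq:A}
A_iV_i\le\beta x_i^2,\qquad A_i\xi_i^2\le\beta V_i.
\end{equation}
Since $2/p<\la$, we also have
\begin{equation}
\label{eq:M}
M\le\sum_iA_i\xi_i^2+\beta\,(1-\VV(x)).
\end{equation}

Next we bound $\Lambda_i$ from below. Integration by parts gives
\[
\int_0^uwh_i'=w(u)h_i(u)+\int_0^u(-w')\,h_i.
\]
Moreover $\int_u^\infty\rho\ge\rho(u)$, because $u^{d/p}$ is increasing. As $-w'\ge0$ and $h_i\ge0$, Fubini's theorem yields
\begin{equation}
\label{eq:Lambda}
q\Lambda_i\ge\int_0^\infty h_i\,(w-w')\,\rho.
\end{equation}
In particular $\Lambda_i\ge\EE[h_i]=1-A_i$.

The weight $(w-w')\rho$ is nonnegative. Since $\rho+\rho'=\frac d{pu}\,\rho$, another integration by parts shows that, for $\alpha>0$,
\[
\int_0^\infty u^\alpha(w-w')\,\rho=\Big(\alpha+\frac dp\Big)\,q\,\EE[u^{\alpha-1}].
\]
By Lemma~\ref{lem:center} we have $h_i\ge\la x_i^2u^{2/p}-2V_iu$. Inserting this in \eqref{eq:Lambda}, and taking $\alpha=2/p$ and $\alpha=1$, we get
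\[
\Lambda_i\ge(d+2)\,\beta x_i^2-(2+2d/p)\,V_i.
\]
As $p>2$, we have proved
\begin{equation}
\label{eq:Lambda2}
\Lambda_i\ge1-A_i,\qquad\Lambda_i\ge(d+2)\,(\beta x_i^2-V_i).
\end{equation}

\smallskip
\emph{Step 3. Positivity of $S$.} Let
\[
C_i=\beta V_i-A_i\xi_i^2+\frac\beta{d+2},
\]
which is positive by \eqref{eq:A}. We claim that, for every $i$,
\begin{equation}
\label{eq:claim}
(\beta x_i-A_i\xi_i)^2\le\Lambda_iC_i.
\end{equation}
This is clear if $x_i=0$. Otherwise put $Y=\beta x_i^2-A_iV_i$, so that $0\le Y\le\beta x_i^2$ by \eqref{eq:A}. The two inequalities in \eqref{eq:Lambda2} give
\[
Y-\Lambda_iV_i\le\beta x_i^2-V_i\le\frac{\Lambda_i}{d+2}.
\]
Multiplying by $Y$ we obtain
\[
Y^2\le\Lambda_i\Big(YV_i+\frac{\beta x_i^2}{d+2}\Big),
\]
and \eqref{eq:claim} follows on dividing by $x_i^2$.

By \eqref{eq:claim} we have $2s\nu_i(\beta x_i-A_i\xi_i)\le\Lambda_i\nu_i^2+C_is^2$. We add these inequalities over the $d+1$ indices $i\notin J$. Since $\sum_i\nu_ix_i=s$, we get
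\[
S\ge\Big(2\beta-M-\sum_{i\notin J}C_i\Big)s^2.
\]
By \eqref{eq:A} and \eqref{eq:M},
\[
M+\sum_{i\notin J}C_i\le\beta\,(1-\VV(x))+\beta\,\VV(x)+\frac{d+1}{d+2}\,\beta.
\]
Hence $S\ge\beta s^2/(d+2)\ge0$, which proves \eqref{eq:jacobian}.

If $k=1$, the only set $J$ is the empty one, and $\nu^J$ spans $N$. Equality in \eqref{eq:jacobian} forces $S=0$. So $s=0$, and then $\sum_i\Lambda_i\nu_i^2=0$ by \eqref{eq:S}. When $x_i\ne0$ we have $\Lambda_i\ge1-A_i>0$ by Lemma~\ref{lem:monotone}, and therefore $\nu_i=0$.
\end{proof}

\section{The isoperimetric problem in the $\ell_p$-ball}

We now combine the case $k=1$ of Theorem~\ref{thm:jacobian} with Bobkov's inequality.

\begin{theorem}
\label{thm:isop}
Let $2<p<\infty$, $n\ge2$ and $C=B_p^n$. Every measurable set $E\subset C$ satisfies
\begin{equation}
\label{eq:isop}
P_C(E)\ge\sqrt{2\pi}\;|B_p^{n-1}|\;I_\gamma\Big(\frac{|E|}{|C|}\Big).
\end{equation}
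In particular, if $|E|=|C|/2$ then $P_C(E)\ge|B_p^{n-1}|$. Equality holds in this last inequality if and only if $E$ coincides, up to a null set, with one of the sets $C\cap\{\pm x_i>0\}$.
\end{theorem}

\begin{proof}
By scaling we may replace $C$ by $K$, and $|B_p^{n-1}|$ by $\kappa_{n-1}$. We may also assume that $P_K(E)<\infty$. For $x\in K$ and $a\in\rr^n$ let
\[
\Psi(x,a)=\Big(\int_0^\infty Q_{x,u}(a)\,\rho_{n-1}(u)\,du\Big)^{1/2}.
\]
This function is continuous by dominated convergence, and it is $1$-homogeneous in $a$. By Theorem~\ref{thm:jacobian}, $\Psi(x,a)\le|a|$.

Let $\phi:\intt(K)\to[0,1]$ be locally Lipschitz. By Lemma~\ref{lem:theta}, the Cauchy--Schwarz inequality and \eqref{eq:kappa},
\begin{align*}
\int|\nabla(\phi\circ\Theta_\eps)|\,d\gamma_{n+2}
&\le\frac{e^\eps}{(2\pi)^{n/2}}\int_K\int_0^\infty\sqrt{Q_{x,u}(\nabla\phi)}\;u^{(n-1)/p}e^{-u}\,du\,dx\\
&\le\frac{e^\eps}{\sqrt{2\pi}\,\kappa_{n-1}}\int_K\Psi(x,\nabla\phi)\,dx.
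\end{align*}
By Lemma~\ref{lem:theta}(ii), the image of $\gamma_{n+2}$ under $\Theta_\eps$ is a probability measure on $K$ with density at most $e^\eps/|K|$. So it converges in total variation to the normalized volume as $\eps\to0$. We apply Theorem~\ref{thm:bobkov} to $\phi\circ\Theta_\eps$ and let $\eps\to0$. This gives
\[
I_\gamma\Big(\frac1{|K|}\int_K\phi\Big)\le\frac1{|K|}\int_KI_\gamma(\phi)+\frac1{\sqrt{2\pi}\,\kappa_{n-1}}\int_K\Psi(x,\nabla\phi).
\]

Now take such functions $\phi_j$ converging in $L^1(K)$ to the characteristic function of $E$, with $\int_K|\nabla\phi_j|\to P_K(E)$. They are obtained by truncating those of \cite[Thm.~3.9]{afp}. Then $\int_KI_\gamma(\phi_j)\to0$, and Reshetnyak's continuity theorem \cite[Thm.~2.39]{afp} yields
\begin{equation}
\label{eq:refined}
\sqrt{2\pi}\,\kappa_{n-1}\,I_\gamma\Big(\frac{|E|}{|K|}\Big)\le\int_{\ptl^*E\cap\intt(K)}\Psi(x,\nu)\,dH^{n-1}\le P_K(E),
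\end{equation}
where $\nu$ is the inner unit normal to $E$. This proves \eqref{eq:isop}.

The coordinate halves of $K$ have relative perimeter $\kappa_{n-1}$. Conversely, suppose that $|E|=|K|/2$ and $P_K(E)=\kappa_{n-1}$. By \eqref{eq:refined}, $\Psi(x,\nu)=1$ almost everywhere on $\ptl^*E\cap\intt(K)$. By the last assertion of Theorem~\ref{thm:jacobian}, almost every point of this set lies on a coordinate hyperplane. So $E$ has zero perimeter in the intersection of $\intt(K)$ with each open orthant. Up to a null set, $E$ is therefore a union of some of these $2^n$ congruent pieces.

Let $\chi:\{-1,1\}^n\to\{-1,1\}$ equal $1$ exactly on the orthants that make up $E$. Two adjacent pieces share a face of area $2^{1-n}\kappa_{n-1}$. In terms of the Fourier--Walsh coefficients of $\chi$, we get
\[
P_K(E)=\kappa_{n-1}\sum_{I\subset\{1,\dots,n\}}\#I\;\hat\chi(I)^2,\qquad\sum_I\hat\chi(I)^2=1,\qquad\hat\chi(\emptyset)=0.
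\]
Hence $\hat\chi(I)=0$ unless $\#I=1$, and $\chi$ is linear. A linear function on $\{-1,1\}^n$ with values $\pm1$ is a coordinate function or its negative.
\end{proof}

\begin{corollary}
\label{cor:cheeger}
For $2<p<\infty$, the Cheeger constant of $C=B_p^n$ is
\[
\inf_{0<|E|<|C|}\frac{P_C(E)}{\min\{|E|,|C\setminus E|\}}=\frac{2\,|B_p^{n-1}|}{|B_p^n|}=\frac{\Gamma\big(1+\frac np\big)}{\Gamma\big(1+\frac1p\big)\,\Gamma\big(1+\frac{n-1}p\big)}.
\]
\end{corollary}

\begin{proof}
By concavity, $\sqrt{2\pi}\,I_\gamma(v)\ge2\min\{v,1-v\}$. So \eqref{eq:isop} gives the lower bound, which is attained by $C\cap\{x_1>0\}$.
\end{proof}

\begin{corollary}
\label{cor:level}
For $2<p<\infty$, every continuous function $f:\intt(B_p^n)\to\rr$ has a level set with $H^{n-1}$ measure at least $|B_p^{n-1}|$.
\end{corollary}

\begin{proof}
Let $c$ be a median of $f$. We may assume that $H^{n-1}(f^{-1}(c))<\infty$, so that $f^{-1}(c)$ has zero volume. The open set $E=\{f<c\}$ then has half the volume of $B_p^n$, and its boundary is contained in $f^{-1}(c)\cup\ptl B_p^n$. So $E$ has finite perimeter \cite[Prop.~3.62]{afp}, and its relative perimeter is at most $H^{n-1}(f^{-1}(c))$. Theorem~\ref{thm:isop} completes the proof.
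\end{proof}

\section{The waist of the $\ell_p$-ball}

In order to use Gromov's theorem, we first estimate the Gaussian measure of the neighborhoods of a lifted fiber.

\begin{lemma}
\label{lem:lift}
Let $1\le k\le n-1$ and $d=n-k$. Let $Z\subset K$ be compact and $d$-rectifiable, and let $\tilde Z=\Theta_\eps^{-1}(Z)$. Then
\[
\limsup_{r\to0}\frac{\gamma_{n+2}(\tilde Z_r)}{\omega_kr^k}\le\frac{e^\eps}{(2\pi)^{k/2}}\,\frac{H^d(Z)}{\kappa_d}.
\]
\end{lemma}

\begin{proof}
Let $\varphi$ be the density of $\gamma_{n+2}$, and let $\Xi=(\Theta_\eps,\zeta)$. By Lemma~\ref{lem:theta}(i), $\tilde Z$ is the image of $(Z\cap\intt(K))\times\rr^2$ under the $C^1$ diffeomorphism $\Xi^{-1}$. So the compact subsets of $\tilde Z$ are $(d+2)$-rectifiable.

Fix $T>0$. The function $U$ is continuous and proper, so $A=\tilde Z\cap\{U\le T+1\}$ is compact. For small $r$ we have $\tilde Z_r\cap\{U\le T\}\subset A_r$. If $L$ is a Lipschitz constant of $\Theta_\eps$, then $\Theta_\eps(\tilde Z_r)\subset Z_{Lr}$. By Lemma~\ref{lem:theta}(ii),
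\[
\gamma_{n+2}(\tilde Z_r)\le\gamma_{n+2}(A_r)+\frac{e^\eps\,|Z_{Lr}|}{(2\pi)^{n/2}}\int_T^\infty u^{n/p}e^{-u}\,du.
\]
Theorem~\ref{thm:minkowski} gives $|Z_{Lr}|=O(r^k)$. We apply \eqref{eq:weighted} to $A$, and then let $T\to\infty$, to get
\begin{equation}
\label{eq:content}
\limsup_{r\to0}\frac{\gamma_{n+2}(\tilde Z_r)}{\omega_kr^k}\le\int_{\tilde Z}\varphi\,dH^{d+2}.
\end{equation}

We compute this integral by the area formula for $\Xi^{-1}$ on $(Z\cap\intt(K))\times\rr^2$. On this set $H^{d+2}$ is the product of $H^d$ and the Lebesgue measure \cite[3.2.23]{fed}. At $H^d$-almost every $x\in Z$, let $N_x$ be the orthogonal complement of the approximate tangent space of $Z$.

Recall that the Jacobian of an invertible linear map $G$ on a subspace equals $|\det G|$ times the Jacobian of $(G^{-1})^{\mathsf T}$ on the orthogonal complement of that subspace. For $G=d\Xi^{-1}$, the latter is the Jacobian of the map $a\mapsto\nabla\escpr{a,\Theta_\eps}$ on $N_x$. By Lemma~\ref{lem:theta}(iii), it is at most
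\[
u^{-k/p}\,\big({\det}_{N_x}Q_{x,u}\big)^{1/2}.
\]
The function $(\varphi\circ\Xi^{-1})\,|\det d\Xi^{-1}|$ is the density of the image of $\gamma_{n+2}$ under $\Xi$. For fixed $x$, the change of variable from $\zeta$ to $u$ turns it into the density in Lemma~\ref{lem:theta}(ii). Therefore
\[
\int_{\tilde Z}\varphi\,dH^{d+2}\le\frac{e^\eps}{(2\pi)^{n/2}}\int_Z\int_0^\infty\big({\det}_{N_x}Q_{x,u}\big)^{1/2}\,u^{d/p}e^{-u}\,du\,dH^d(x).
\]
By the Cauchy--Schwarz inequality and Theorem~\ref{thm:jacobian}, the inner integral is at most $\Gamma(1+d/p)=(2\pi)^{d/2}/\kappa_d$. Together with \eqref{eq:content}, this proves the lemma.
\end{proof}

\begin{theorem}
\label{thm:waist}
Let $2<p<\infty$ and $1\le k\le n-1$. Every admissible map $f:\intt(B_p^n)\to\rr^k$ satisfies
\[
\sup_{c\in\rr^k}H^{n-k}(f^{-1}(c))\ge|B_p^{n-k}|.
\]
Equality holds for the projection onto $k$ coordinates, and so $\WW_k(B_p^n)=|B_p^{n-k}|$.
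\end{theorem}

\begin{proof}
Let $d=n-k$. We may assume that all the fibers of $f$ have finite $H^d$ measure. For $0<\mu<1$, the map $f_\mu(x)=f(\mu x/\ell)$ is continuous on $K$, and its fibers are compact and $d$-rectifiable.

We apply Theorem~\ref{thm:gromov} to $f_\mu\circ\Theta_\eps$. It provides a fiber $Z$ of $f_\mu$ such that $\tilde Z=\Theta_\eps^{-1}(Z)$ satisfies
\[
\liminf_{r\to0}\frac{\gamma_{n+2}(\tilde Z_r)}{\omega_kr^k}\ge\frac1{(2\pi)^{k/2}}.
\]
By Lemma~\ref{lem:lift}, $H^d(Z)\ge e^{-\eps}\kappa_d$. So $f$ has a fiber of measure at least $e^{-\eps}\mu^d\,|B_p^d|$. Letting $\eps\to0$ and $\mu\to1$ we obtain the inequality.

The fibers of a coordinate projection are homothetic to $\intt(B_p^d)$ with ratio at most one, and the ratio is one for the central fiber.
\end{proof}

\begin{corollary}
\label{cor:axes}
Let $2<p<\infty$, $0<a_1\le\dots\le a_n$, and
\[
C=\Big\{x\in\rr^n:\sum_i|x_i/a_i|^p\le1\Big\}.
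\]
Then $\WW_k(C)=a_1\cdots a_{n-k}\,|B_p^{n-k}|$ for $1\le k\le n-1$. Moreover, $C\cap\{x_n>0\}$ has the least relative perimeter among the subsets of $C$ of volume $|C|/2$.
\end{corollary}

\begin{proof}
The diagonal map with entries $a_i$ takes $B_p^n$ onto $C$. It preserves admissibility and ratios of volumes, and its Jacobian on every $d$-dimensional subspace is at least $a_1\cdots a_d$. So the lower bounds follow from Theorems~\ref{thm:waist} and \ref{thm:isop}. They are attained by the projection onto the last $k$ coordinates and by $C\cap\{x_n>0\}$.
\end{proof}

\begin{remark}
By Brunn's theorem, the largest fiber of a surjective linear map on $B_p^n$ is the central one. So Theorem~\ref{thm:waist} contains the inequality of Meyer and Pajor \cite{me-pa} for $p>2$, which was not used in the proof.
\end{remark}

\begin{remark}
\label{rem:p<2}
For $1\le d\le n-1$, the section of $B_p^n$ by the span of $e_1+e_2,e_3,\dots,e_{d+1}$ has volume $2^{1/2-1/p}\,|B_p^d|$. Hence Theorems~\ref{thm:isop} and \ref{thm:waist} are false for $1\le p<2$, in every dimension and codimension. Together with the known cases $p=2$ and $p=\infty$, this shows that $\WW_k(B_p^n)=|B_p^{n-k}|$ if and only if $p\ge2$.
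\end{remark}

\begin{remark}
\label{rem:contraction}
Suppose that an $L$-Lipschitz map takes $\gamma_m$ to the normalized volume of a convex body $C\subset\rr^n$. Transporting Theorem~\ref{thm:gromov} as in \cite{klartag} gives the lower bound $|C|\,(\sqrt{2\pi}L)^{-k}$ for the waist. The same theorem with $k=n$ forces $(\sqrt{2\pi}L)^n\ge|C|$. So this bound is at most $|C|^{(n-k)/n}$. For the cube this is the exact value. For $C=B_p^n$ with $p<\infty$ it is smaller than $|B_p^{n-k}|$, because $|B_p^d|^{1/d}$ is strictly decreasing in $d$. The average in Theorem~\ref{thm:jacobian} thus cannot be replaced by a Lipschitz bound.
\end{remark}

\end{document}
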